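\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\id}{\mathsf{id}}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Step}[1]{\medskip\noindent{\sc Step~#1.} }
\let\le=\leqslant
\let\ge=\geqslant

\begin{document}

\title[The squeezing function for branched coverings of the ball]{On the squeezing function for branched coverings of the ball}
\author{Claude}
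\date{Autonomous unpublished manuscript}

\begin{abstract}
The squeezing function of a complex manifold exists only if the manifold is biholomorphic to a bounded domain. We prove that this is the case for the universal branched covering of the unit ball along any family of sufficiently distant hyperplanes, and we determine its squeezing function up to a bounded error on the hyperbolic scale. As a consequence, in every dimension $n\ge2$ there are bounded domains, arbitrarily close to the ball but not biholomorphic to it, which cover compact K\"ahler manifolds of negative sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}
\noindent Let $X$ be a connected complex manifold of dimension $n$, and let $\mathcal U(X)$ be the set of injective holomorphic maps from $X$ to the unit ball $\B\subset\C^n$. If $\mathcal U(X)\neq\emptyset$, the \textsl{squeezing function} of $X$ is
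\[
S_X(x):=\sup\big\{s\colon s\B\subset F(X)\text{ for some }F\in\mathcal U(X)\text{ with }F(x)=0\big\},
\]
and $X$ is called \textsl{uniformly squeezing} if $\inf S_X>0$. The function is due to Deng, Guan and Zhang \cite{DGZ}. It originates in the work of Liu, Sun and Yau \cite{LSY} and Yeung \cite{Yeung} on the equivalence of invariant metrics.

In the plane, elements of $\mathcal U(X)$ are supplied by the conformal maps onto circularly slit disks. Ng, Tang and Tsai \cite{NTT} proved that these maps are extremal for an annulus. Gumenyuk and Roth \cite{GR} showed that this fails in higher connectivity; see also \cite{Sol}. One of their tools is the stability of the slit maps when the domain is modified on a set which shrinks to a point. Arosio, Forn{\ae}ss, Shcherbina and Wold \cite{AFSW} used an infinite sequence of small modifications to construct uniformly squeezing complements of Cantor sets.

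For $n\ge2$ there are no such canonical maps, and the first difficulty is to decide whether $\mathcal U(X)$ is empty. A well-known instance is the question whether a complete simply connected K\"ahler manifold of negative curvature is a bounded domain \cite{Yau}, in particular when it covers a compact manifold. Compact negatively curved K\"ahler manifolds which are not ball quotients were found by Mostow and Siu \cite{MS} for $n=2$, by Deraux \cite{Der} for $n=3$, and by Stover and Toledo \cite{ST} for all $n\ge2$. To the best of our knowledge, no such manifold was known to be covered by a bounded domain.

In this paper we show that infinitely many small modifications of the ball can be performed, at all scales, without losing a bounded realization. This gives a Riemann mapping theorem for branched coverings of the ball, together with two-sided estimates for their squeezing functions. It applies to all Stover\,--\,Toledo manifolds whose branch locus has a sufficiently wide collar.

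\section{Main results}
We fix integers $n\ge2$ and $d\ge2$. Let $\omega_\B:=-\ddb\log(1-|p|^2)$ be the hyperbolic metric of $\B\subset\PP^n$, and let $k_\B$ be its distance, normalized by $k_\B(0,p)=\artanh|p|$. Let $\HH$ be a non-empty family of complex hyperplanes meeting $\B$. We call it \textsl{$R$-separated} if $k_\B(H\cap\B,H'\cap\B)\ge R$ for all distinct $H,H'\in\HH$. We always assume this for some $R\ge10$.

Let $V$ be a convex domain in an affine chart of $\PP^n$. A holomorphic map $U\to V$ is a \textsl{standard covering} if it is either biholomorphic or isomorphic to the projection
\[
\{(p,v)\in V\times\C\colon v^d=\ell(p)\}\to V,
\]
where $\ell$ is an affine equation of a member of $\HH$ which meets $V$. By a \textsl{branched covering} of $\B$ we mean a connected complex manifold with a holomorphic map $\pi$ to $\B$ such that, over every hyperbolic ball of radius $1$, each component of the preimage is a standard covering. The critical set of $\pi$ is denoted by $D$. The components of $\pi^{-1}(\bigcup\HH)$ which are not contained in $D$ are called \textsl{free hyperplanes}.

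\begin{remark}\label{RM_universal}
Up to isomorphism, there is exactly one simply connected branched covering without free hyperplanes. We denote it by $X=X(\HH,d)$. It is the completion of the covering of $\B\setminus\bigcup\HH$ that corresponds to the normal subgroup generated by the $d$-th powers of the meridians. Its deck group is transitive on the fibres of $\pi$. If $\HH$ has a single element, then $X$ is the \textsl{Thullen domain}
\[
E:=\{(z,v)\in\C^{n-1}\times\C\colon\rho_E>0\},\qquad\rho_E:=1-|z|^2-|v|^{2d},
\]
with $\pi(z,v)=(z,v^d)$. Otherwise $\pi$ has infinitely many sheets.
\end{remark}

Our main result requires neither a group action nor finiteness of $\HH$.

\begin{theorem}\label{TH_main}
There is $R_0=R_0(n,d)$ such that, for every $R_0$-separated family $\HH$, the manifold $X(\HH,d)$ is biholomorphic to a bounded domain in $\C^n$ and is uniformly squeezing.
\end{theorem}

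For families invariant under a lattice we obtain the following.

\begin{theorem}\label{TH_compact}
For every $n\ge2$ and $\delta\in(0,1)$ there is a domain $\Omega$ with $(1-\delta)\B\subset\Omega\subset\B$ which is not biholomorphic to $\B$ and is the universal covering of a projective manifold carrying a K\"ahler metric of negative sectional curvature.
\end{theorem}

A bounded domain covering a compact manifold is a ball if its boundary is of class $C^2$ \cite{Wong,Rosay}, and it is symmetric if it is convex \cite{Frankel}. By Theorem~\ref{TH_compact}, closeness to the ball cannot replace either hypothesis.

The proof also describes the squeezing function. For $x\in X$ put $t(x):=k_\B\big(\pi(x),\B\cap\bigcup\HH\big)$.

\begin{theorem}\label{TH_squeezing}
There is $C=C(n,d)$ such that the following holds whenever $\HH$ is $R$-separated with $R\ge R_0$.
\begin{itemize}
\item[(A)] For all $x\in X$,
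\[
|\artanh S_X(x)-t(x)|\le C.
\]
\item[(B)] For all $x\in D$,
\[
|S_X(x)-s_d|\le Ce^{-2R},\quad\text{where}\quad s_d:=\Big(1+(d-1)\,d^{-d/(d-1)}\Big)^{-1/2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
The method needs $R$ to be large. It does not decide the case of arbitrary disjoint hyperplanes, and it does not apply to the examples in \cite{MS,Der}.
\end{remark}

We build $X$ by attaching small copies of $E$ near the boundary, one scale at a time. Each intermediate manifold has a collar beyond its boundary. We embed it in its predecessor by placing the new copies of $E$ in the old collar. The manifolds are defined independently of these embeddings, so the errors of one step do not enter the next.

Several ingredients have precedents. The attachment is the connected sum of spherical hypersurfaces of Burns and Shnider \cite{BS}. The embeddings come from a uniform version of Forstneri\v c's splitting lemma \cite[Theorem~4.1]{For}, a tool which was applied to squeezing problems in \cite{DFW}. The domain $E$ also serves as the local model near a branch locus with a wide collar in the work of Guenancia and Hamenst\"adt \cite{GH} on K\"ahler\,--\,Einstein metrics.

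Section~\ref{S_tools} introduces the intermediate manifolds and proves the splitting lemma on them. Section~\ref{S_attach} contains the inductive step. Theorem~\ref{TH_main} is proved in Section~\ref{S_main}, and the other two theorems in Section~\ref{S_last}.

We use small parameters $a,\varepsilon$ and large parameters $M,\Lambda,R_0$. They are chosen in this order, each depending only on $n$, $d$ and its predecessors. The letters $c,C$ denote positive constants depending only on $n$, $d$ and, once it has been fixed, on $a$. The sign $\asymp$ means equivalence up to such constants. We identify real $(1,1)$-forms with Hermitian forms.

\section{Flat charts, plurisubharmonic weights, and a splitting lemma}\label{S_tools}
For $(Z,W)\in\C^{n-1}\times\C$ put $r(Z,W):=\Re W-|Z|^2$. The ball is projectively equivalent to $\{r>0\}$, where $\omega_\B=-\ddb\log r$. The function $r$ is invariant under the Heisenberg translations
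\[
(Z,W)\mapsto\big(Z-Z_0,\ W-2\langle Z,Z_0\rangle+|Z_0|^2+ib\big),\qquad b\in\R,
\]
and it is multiplied by $\lambda$ under the dilation $(Z,W)\mapsto(\sqrt\lambda Z,\lambda W)$.

Consider an $n$-dimensional complex manifold $Y$, a holomorphic map $\pi:Y\to\PP^n$ with critical set $D$, and a smooth function $\rho:Y\to\R$. By \textsl{Siegel coordinates} we mean a map $\zeta=(Z,W)=g\circ\pi$, where $g$ is a projective transformation taking $\B$ onto $\{r>0\}$.

\begin{definition}
A \textsl{flat chart} at $y\in Y$ consists of a neighbourhood $U$ of $y$ and Siegel coordinates $\zeta$ with $\zeta(y)=(0,\rho(y))$ such that $\zeta$ is a standard covering of $10\B$ by $U$ and
\[
\rho=(e^hr)\circ\zeta\ \text{ on }U,\qquad\|h\|_{C^2(10\B)}\le\varepsilon.
\]
If the covering is branched along $\{\ell=0\}$, we also require that $|\ell_W|\le\varepsilon|\ell_Z|$, where the subscripts denote partial derivatives.
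\end{definition}

\begin{definition}\label{DF_adm}
The triple $(Y,\pi,\rho)$ is \textsl{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] The set $\{\rho\ge-2\}$ is compact. The set $Y^+:=\{\rho>0\}$ equals $\pi^{-1}(\B)$ and is a simply connected branched covering of $\B$.
\item[(b)] There is a flat chart at every point $y$ with $|\rho(y)|\le2$.
\item[(c)] On $Y^+$ we have $\frac12\pi^*\omega_\B\le-\ddb\log\rho\le2\pi^*\omega_\B$, and $\log\rho$ is $C_0$-Lipschitz with respect to $\pi^*\omega_\B$.
\item[(d)] On every free hyperplane of $Y^+$ we have $\rho\le1/M$.
\end{itemize}
The constant $C_0=C_0(d)\ge3$ will be specified in Section~\ref{S_attach}.
\end{definition}

\begin{remark}\label{RM_Morse}
By (b), the function $\rho$ has no critical points in the compact set $\{|\rho|\le2\}$. At a point of $D$ this is seen by differentiating along the branch hyperplane. Hence the sets $\{\rho>b\}$, $|b|<2$, are diffeomorphic to $Y^+$. In particular, they are connected and simply connected.
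\end{remark}

Flat charts will always be produced by rescaling.

\begin{lemma}\label{LM_zoom}
For every $K\ge1$ there is $\mu_0=\mu_0(K,\varepsilon)$ with the following property. Let $|\rho(y)|\le2$. Suppose that, in some Siegel coordinates with $|\zeta(y)|\le K$, a neighbourhood of $y$ is a standard covering of the ball of radius $1/K$ about $\zeta(y)$, and that on this neighbourhood
\[
\rho=\mu\,(e^hr)\circ\zeta,\qquad\|h\|_{C^2}\le K,\qquad\mu\ge\mu_0.
\]
In the branched case suppose also that $|\ell_W|\le K\,|\ell_Z+2\overline{Z(y)}\ell_W|$. Then there is a flat chart at $y$.
\end{lemma}
\begin{proof}
Move $\zeta(y)$ to the real $W$-axis by a Heisenberg translation. This replaces $\ell_Z$ by $\ell_Z+2\overline{Z(y)}\ell_W$. Then dilate by $\lambda=\mu e^{h(\zeta(y))}$. The function $h$ is replaced by $h-h(\zeta(y))$. In the new coordinates, its $C^2$-norm on $10\B$ and the quotient $|\ell_W|/|\ell_Z|$ are $O(\mu^{-1/2})$, with constants depending on $K$. Take for $U$ the component over $10\B$ that contains $y$.
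\end{proof}

\begin{remark}\label{RM_Thullen}
Suppose that $\{w=0\}\in\HH$ in coordinates $(z,w)$ on $\B$, and let $\pi(z,v)=(z,v^d)$. Let $L\subset\partial E$ be compact, and let $\rho=\mu e^q\rho_E$ near $L$, where $q$ is smooth and vanishes near $\{v=0\}$. Then $q$ is locally a smooth function of $\pi$, and $\{w=0\}$ is transversal to $\partial\B$. By compactness, Lemma~\ref{LM_zoom} applies in a neighbourhood of $L$, with this neighbourhood and $K$ independent of $\mu$.
\end{remark}

For the rest of this section, $(Y,\pi,\rho)$ is admissible. Fix a smooth function $\Phi:\R\to\R$ with $\Phi'<0<\Phi''$ and $\Phi=-\log$ on $[1,\infty)$, and put
\[
\vartheta:=\ddb\,\Phi(\rho).
\]
The form $\ddb\,\Phi(r)=-\Phi'(r)|dZ|^2+\Phi''(r)|\partial r|^2$ is positive definite. Hence, for small $\varepsilon$,
\begin{equation}\label{EQ_theta}
\vartheta\asymp|d\zeta|^2\ \text{ in flat charts},\qquad\vartheta\asymp\pi^*\omega_\B\ \text{ on }\{\rho\ge1\}.
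\end{equation}
In particular, $\Phi(\rho)$ is plurisubharmonic on $\{\rho>-2\}$. The form $\vartheta$ degenerates along $D$, and the next lemma corrects this.

We call $\zeta:U\to9\B$ a \textsl{cap chart} if $\zeta$ is a biholomorphic map given by Siegel coordinates and $\rho=(e^hr)\circ\zeta$ with $\|h\|_{C^2}\le2\varepsilon$. The first relation in \eqref{EQ_theta} holds in cap charts as well.

\begin{lemma}\label{LM_metric}
There is a smooth function $\psi$ on $\{\rho>-1\}$ with $|\psi-\Phi(\rho)|\le1$ such that $\omega:=\ddb\psi$ is a K\"ahler metric, $\omega\ge\vartheta/2$, and the following holds.
\begin{itemize}
\item[(A)] Every $y$ with $\rho(y)\ge-1/2$ is the centre of a holomorphic coordinate ball of radius $c$ in which $\omega\asymp$ the Euclidean metric. If $\rho(y)\ge2$, these coordinates depend only on the map $\pi$ near $y$.
\item[(B)] In every cap chart, $\omega\asymp|d\zeta|^2$ on $\{|\zeta|<1/4\}$.
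\end{itemize}
\end{lemma}
\begin{proof}
If $-2\le\rho(y)<2$, take a flat chart at $y$. If $\rho(y)\ge2$, move $\pi(y)$ to the origin by an automorphism of $\B$. In both cases, (c) and \eqref{EQ_theta} give a neighbourhood of $y$ which is a standard covering of a Euclidean ball of radius $c$ about the image of $y$, and on which $\vartheta$ is equivalent to the pull-back of the Euclidean metric. The transition maps between these Euclidean balls are holomorphic and uniformly bi-Lipschitz on smaller balls. Thus all their derivatives are bounded there.

Fix a constant $c_1$ much smaller than this radius. Choose a maximal $c_1$-separated subset $\{y_i\}$ of $D\cap\{\rho\ge-2\}$ for the length metric of $\vartheta$. In the chart at $y_i$ write $\ell_i=v_i^d$, where $|\nabla\ell_i|=1$. Let $\chi_i$ be the pull-back of a cut-off function with bounded $C^2$-norm, equal to $1$ within distance $3c_1$ of $y_i$ and supported within distance $Cc_1$. The supports have bounded overlap, by comparison of volumes. The Cauchy\,--\,Schwarz inequality gives
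\[
\tfrac12\chi_i^2|dv_i|^2-C\vartheta\le\ddb|\chi_iv_i|^2\le2\chi_i^2|dv_i|^2+C\vartheta.
\]
So for a small constant $c_2$, the function $\psi:=\Phi(\rho)+c_2\sum_i|\chi_iv_i|^2$ satisfies
\[
\omega\ge\vartheta/2\qquad\text{and}\qquad\omega\asymp\vartheta+\sum_i\chi_i^2|dv_i|^2.
\]
Within distance $c_1$ of $D$, use as coordinates $v=\ell^{1/d}$ and $n-1$ orthonormal affine coordinates along the branch hyperplane. The quotients $v_i/v$ are holomorphic and bounded above and below, so $\omega$ is equivalent to the Euclidean metric. At any fixed positive distance from $D$ we have $\omega\asymp\vartheta$, and the affine coordinates themselves can be used. This proves (A) and (B).
\end{proof}

The \textsl{cap} of a cap chart is the compact set
\[
P:=\{y\in U\colon\rho\ge-2a,\ |W|\le6a\}\subset\{|\zeta|\le4\sqrt a\}.
\]
Its $\vartheta$-diameter is $O(\sqrt a)$. We fix $a<10^{-3}$ so small that whenever two caps meet, each lies in the part $\{|\zeta|<1/4\}$ of the chart of the other. We also fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on $(-\infty,3a]$ and $0$ on $[4a,\infty)$.

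Let $(U_j,\zeta_j)$ be finitely many cap charts with pairwise disjoint caps $P_j$. For $0\le\tau\le a$ put $Y_\tau:=\{\rho>-a-\tau\}$ and
\begin{equation}\label{EQ_AB}
\begin{aligned}
A_\tau&:=Y_\tau\setminus\bigcup\nolimits_j\{y\in U_j\colon|W_j|\le2a-\tau\},\\
B_\tau&:=Y_\tau\cap\bigcup\nolimits_j\{y\in U_j\colon|W_j|<5a+\tau\}.
\end{aligned}
\end{equation}
Near $P_j$ we identify points with their coordinates $\zeta_j$. In the following version of Forstneri\v c's lemma, the constants depend neither on $Y$ nor on the number of caps.

\begin{proposition}\label{PR_split}
Let $\gamma$ be a holomorphic map on $A_a\cap B_a$ with $|\gamma-\id|\le\eta$ in the coordinates $\zeta_j$. If $\eta\le c$, then there are injective holomorphic maps $\alpha:A_{a/4}\to Y_a$ and $\beta:B_{a/4}\to Y_a$ such that
\[
\alpha=\beta\circ\gamma\quad\text{on }A_0\cap B_0.
\]
Each of them moves a point $y$ by an $\omega$-distance at most $C\eta/\max\{1,\rho(y)\}$.
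\end{proposition}

\begin{proof}
Note first that the $\omega$-ball of radius $c\delta$ about a point of $A_{\tau-\delta}$ lies in $A_\tau$. The same holds for the sets $B_\tau$.

\Step1 Let $\xi$ be a holomorphic vector field on $A_\tau\cap B_\tau$ with $|\xi|\le\eta$. We claim that $\xi=u-u'$, where $u$ and $u'$ are holomorphic vector fields on $A_\tau$ and $B_\tau$, and
\begin{equation}\label{EQ_linear}
|u|,\ |u'|\le\frac{C\delta^{-n}\eta}{\max\{1,\rho\}}\quad\text{on $A_{\tau-\delta}$ and $B_{\tau-\delta}$, respectively},
\end{equation}
for all $\delta\in(0,\tau)$.

By Lemma~\ref{LM_metric}\,(A), we can cover $Y_a$ by coordinate balls of a fixed radius, each of which meets at most $C$ others, with a subordinate partition of unity $\{\phi_i\}$ bounded in $C^2$. Patching the coordinate metrics, we get a Hermitian metric on $TY\otimes K_Y^{-1}$ with bounded curvature.

For each $j$ choose one of the balls meeting $P_j$. Let $m_{ij}$ be its distance from the $i$-th ball in the intersection graph of the cover, and put $\theta_j:=\sum_im_{ij}\phi_i$. Then $\theta_j\le C$ on $P_j$, and the first and second derivatives of $\theta_j$ are bounded. The graph has bounded valence. Moreover, each ball meets at most $C$ caps, because the caps are disjoint and have volume at least $c$. Hence, for a large constant $\kappa$,
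\begin{equation}\label{EQ_sum}
\sum_je^{-\kappa\theta_j}\le C.
\end{equation}
For a still larger constant $\kappa'\ge2$, multiply the bundle metric by $e^{-\kappa'\psi+2\kappa\theta_j}$. The Nakano curvature of the new metric is at least $\omega\otimes\id$.

We use the H\"ormander\,--\,Demailly theorem \cite[Chapter~VIII, Theorem~6.1]{Dem}. It states that, for a bundle with this curvature bound on a weakly pseudoconvex K\"ahler manifold, every $\bar\partial$-closed $(n,1)$-form in $L^2$ has a $\bar\partial$-primitive of no greater $L^2$-norm. The manifold $Y_\tau$ is weakly pseudoconvex, since it is a relatively compact sublevel set of $\Phi(\rho)$.

Put $\chi_j:=\chi(|W_j|)$ on $Y_\tau\cap P_j$ and $\chi_j:=0$ elsewhere. We regard $\xi\,\bar\partial\chi_j$ as an $(n,1)$-form with values in $TY\otimes K_Y^{-1}$ and obtain a vector field $u_j$ on $Y_\tau$ with
\[
\bar\partial u_j=\xi\,\bar\partial\chi_j,\qquad\int_{Y_\tau}|u_j|^2e^{-\kappa'\psi+2\kappa\theta_j}\,\omega^n\le C\eta^2.
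\]
The fields $\chi_j\xi-u_j$ on $A_\tau$ and $(\chi_j-\mathbf 1_{P_j})\xi-u_j$ on $B_\tau$ are holomorphic and satisfy the same estimate. The functions $\psi$ and $\theta_j$ have bounded oscillation on coordinate balls. By the mean value inequality, the two fields are therefore bounded by $C\delta^{-n}\eta\,e^{\kappa'\psi/2-\kappa\theta_j}$ on $A_{\tau-\delta}$ and $B_{\tau-\delta}$, respectively. Let $u$ and $u'$ be their sums over $j$. Then \eqref{EQ_linear} follows from \eqref{EQ_sum}.

\Step2 Put $\delta_i:=2^{-i}a/20$, $\tau_0:=a$ and $\tau_{i+1}:=\tau_i-5\delta_i$, so that $\tau_i>a/2$. Start with $\gamma_0:=\gamma$ and $\eta_0:=\eta$.

Suppose that $|\gamma_i-\id|\le\eta_i$ on $A_{\tau_i}\cap B_{\tau_i}$. Apply Step~1 to $\xi=\gamma_i-\id$. If $\delta_i^{-n-1}\eta_i$ is small, then the flows of $u$ and $u'$ exist for times in $[-1,1]$ on $A_{\tau_i-3\delta_i}$ and $B_{\tau_i-3\delta_i}$. Let $\alpha_i$ and $\beta_i$ be the time-one maps, which are holomorphic and injective, and put
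\[
\gamma_{i+1}:=\beta_i\circ\gamma_i\circ\alpha_i^{-1}\quad\text{on }A_{\tau_{i+1}}\cap B_{\tau_{i+1}}.
\]
The linear term $u'+\xi-u$ of $\gamma_{i+1}-\id$ vanishes. By \eqref{EQ_linear} and the Cauchy estimates, we may thus take
\[
\eta_{i+1}:=C\delta_i^{-2n-1}\eta_i^2.
\]
If $\eta$ is small, this recursion gives $\sum_i\delta_i^{-n-1}\eta_i\le C\eta$, so the construction can be continued indefinitely.

The maps $\alpha_i\circ\dots\circ\alpha_0$ and $\beta_i\circ\dots\circ\beta_0$ converge uniformly on $A_{a/4}$ and $B_{a/4}$. Their limits $\alpha$ and $\beta$ satisfy the stated bound by \eqref{EQ_linear}. They are $C^1$-close to the identity, hence locally biholomorphic, and they are limits of injective maps. Therefore they are injective. Finally, $\alpha=\beta\circ\gamma$ on $A_0\cap B_0$ because $\gamma_i\to\id$.
\end{proof}

\section{Attaching Thullen domains near the boundary}\label{S_attach}
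We first fix a weight on $E$. The function
\[
-\log|1-v|-\Re\sum_{j=1}^{2d}\frac{v^j}j
\]
is harmonic in $\C\setminus\{1\}$ and is $O(|v|^{2d+1})$ at the origin. Multiply it by a radial cut-off function which vanishes for $|v|\le b$ and equals $1$ for $|v|\ge2b$, and call the result $f$. The Laplacian of $f$ is supported in $\{b\le|v|\le2b\}$ and is $O(b^{2d-1})$. On the other hand,
\[
-\ddb\log\rho_E\ge\frac{d^2|v|^{2d-2}}{(1-|v|^{2d})^2}\,|dv|^2.
\]
So we can fix $b=b(d)$ and then $C_0\ge3$ such that, for every $\varepsilon\in(0,1)$,
\begin{equation}\label{EQ_f}
e^{(2-\varepsilon)f}\rho_E\ \text{ satisfies condition (c) on $E$.}
\end{equation}
For the Lipschitz bound we have used that $f$ vanishes near $0$ and that $1-|v|^{2d}\le2d\,|1-v|$.

\begin{proposition}\label{PR_step}
Let $\HH$ be $R_0$-separated, and let $(Y,\pi,\rho)$ be admissible. Then there are an admissible triple $(Y',\pi',\rho')$ and an injective holomorphic map $\iota:Y'\to\{\rho>-2\}$ with the following properties.
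\begin{itemize}
\item[(A)] The set $\{\rho>1\}$ is also an open subset of $Y'$, and on it $\pi'=\pi$ and $\rho'=\Lambda\rho$.
\item[(B)] On this set, $\dist_\omega(\iota(y),y)\le C/(M\rho(y))$.
\end{itemize}
\end{proposition}

\begin{proof}
\Step1 \textit{Choice of the caps.}
Let $H_j$ be the free hyperplanes of $Y^+$ on which $\max\rho>1/(\Lambda M)$. By compactness, there are finitely many. Take a flat chart at a point $y_j\in H_j$ where the maximum is attained. At this point, the form $\partial\rho=e^h\big(\frac12dW+r\,\partial h\big)$ vanishes on the tangent space of $H_j$. Hence $H_j$ has an equation
\[
W=\rho(y_j)+2\langle Z,Z_0\rangle\quad\text{with}\quad|Z_0|\le C\varepsilon\rho(y_j).
\]

The chart is unbranched. Indeed, a branch hyperplane satisfies $|\ell_W|\le\varepsilon|\ell_Z|$. So it differs from the hyperplane above and contains a point $(Z,200)$ with $|Z|\le11$. This point lies within hyperbolic distance $C\log(\Lambda M)$ of $(0,\rho(y_j))$, which is impossible for large $R_0$.

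After a small Heisenberg translation we obtain a cap chart $(U_j,\zeta_j)$ in which
\[
H_j=\{W_j=s_j,\ |Z_j|^2<s_j\},\qquad\frac1{\Lambda M}<s_j\le\frac2M.
\]
The caps are pairwise disjoint. If $P_i$ meets $P_j$, then $y_i\in U_j$ by the choice of $a$, and so $k_\B(\pi(y_i),\pi(y_j))\le C\log(\Lambda M)<R_0$. Thus $y_i$ lies over the same hyperplane as $y_j$, whence $y_i\in H_j$ and $i=j$. We use the notation \eqref{EQ_AB} for these caps.

\Step2 \textit{Construction of $Y'$.}
We work near one cap and omit the index $j$. The formulas
\[
z=\frac{2\sqrt s\,Z}{W+s},\qquad w=\frac{W-s}{W+s}
\]
define a projective map of $\{r>0\}$ onto $\B$ which takes $\{W=s\}$ to $\{w=0\}$. For $|W|>s$ let $v=v(W)$ be the principal $d$-th root of $w$. The map $\sigma(Z,W):=(z,v)$ is injective, and
\begin{equation}\label{EQ_sigma}
\rho_E\circ\sigma=\frac{4s\,r}{|W+s|^2},\qquad d\cdot(1-v)=\frac{2s}W\Big(1+O\Big(\frac s{|W|}\Big)\Big).
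\end{equation}
Put
\[
\rho^*:=c_0\,s^{1-\varepsilon}e^{(2-\varepsilon)f(v)}\rho_E.
\]
By \eqref{EQ_sigma}, there is a constant $c_0\asymp1$, independent of $s$, for which
\begin{equation}\label{EQ_hstar}
\rho^*\circ\sigma=e^{h^*}r,\qquad h^*=-\varepsilon\log|W|+q(s/W)\qquad\text{for }|W|\ge5s.
\end{equation}
Here $q(0)=0$, and $q$ is bounded in $C^2$ on the disk of radius $1/5$. The reason for the exponent $1-\varepsilon$ is the inequality
\begin{equation}\label{EQ_large}
\Lambda s^{1-\varepsilon}\ge\Lambda^\varepsilon/M.
\end{equation}
Its right-hand side is as large as we please, since $\Lambda$ is chosen after $\varepsilon$ and $M$. This will give flat charts even on the smallest of the attached domains.

Define $\tilde\rho$ on $A_0$ by $\tilde\rho:=\rho$ outside the caps and by
\[
\tilde\rho:=e^{\tilde h}r,\qquad\tilde h:=\chi(|W|)\,h^*+\big(1-\chi(|W|)\big)\,h
\]
in the caps. By \eqref{EQ_hstar},
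\begin{equation}\label{EQ_htilde}
\|\tilde h\|_{C^2}\le C(\varepsilon+1/M)\quad\text{for }2a\le|W|\le6a.
\end{equation}
Let $G$ be the disk $\{|v|<2\}$ with the closed neighbourhood $v\big(\{3a\le|W|\le\infty\}\big)$ of the point $1$ removed. Put
\[
A':=\{y\in A_0\colon\Lambda\tilde\rho>-200\},\qquad T:=\{(z,v)\colon v\in G,\ \Lambda\rho^*>-200\}.
\]
The map $\sigma$ identifies the part $2a<|W|<3a$ of $A'\cap P$ with the part of $T$ that lies over $v(\{2a<|W|<3a\})$. We let $Y'$ be the manifold obtained by gluing every $T_j$ to $A'$ in this way.

On $A'$ put $\pi':=\pi$ and $\rho':=\Lambda\tilde\rho$. On $T$ put $\rho':=\Lambda\rho^*$, and let $\pi'$ be the map $(z,v)\mapsto(z,v^d)$ in the projective coordinates $(z,w)$. These definitions agree on the overlaps. Since $\rho<1$ on the caps, (A) holds.

\Step3 \textit{The new triple is admissible.}

\smallskip\noindent\textsc{Proof of (a).}
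By \eqref{EQ_large}, the set $T$ lies in an arbitrarily small neighbourhood of $\overline E$. In particular, it stays away from $\{|v|=2\}$. Thus the hypersurfaces $|W_j|=5a/2$ cut $\{\rho'\ge-2\}$ into finitely many compact pieces. It is clear that $\{\rho'>0\}=(\pi')^{-1}(\B)$. Over $\B$, the map $\pi'$ is proper and has the required local form, so it is a branched covering.

The set $\{\rho'>0\}$ arises from $Y^+$ by replacing each convex set $\{r>0,\ |W|<3a\}$ with $E\cap\{v\in G\}$. The latter is contractible, being fibred by balls over a simply connected planar domain. The overlap $\{r>0,\ 2a<|W|<3a\}$ is contractible for the same reason. By van Kampen's theorem, $\{\rho'>0\}$ is connected and simply connected.

\smallskip\noindent\textsc{Proof of (b).}
Let $|\rho'(y)|\le2$. We apply Lemma~\ref{LM_zoom} in $A_0$ or in $\{v\in G\}$, with $K\le C$. The resulting chart lies in $Y'$, because $r>-110$ on $10\B$. There are three cases.

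Suppose first that $y\in A'$ lies in none of the sets $P_j\cap\{|W_j|<5a/2\}$. If $y\in B_0$, use the cap chart and \eqref{EQ_htilde}. Otherwise $\tilde\rho=\rho$ within distance $c$ of $y$, and we use the old flat chart at $y$. Here $\mu=\Lambda$.

Suppose next that $y=\sigma(Z,W)\in T$ with $10s\le|W|<5a/2$. Dilate the cap chart by $1/|W(y)|$. By \eqref{EQ_hstar}, the lemma applies with $\mu=\Lambda|W(y)|^{1-\varepsilon}$, which is large by \eqref{EQ_large}. The dilated coordinate $Z(y)$ is bounded, since $|r|\le C/\mu$ at $y$.

At all other points of $T$ we have $|1-v|\ge c$ and $|\rho_E(y)|\le C/\mu$, where $\mu=c_0\Lambda s^{1-\varepsilon}$. Here Remark~\ref{RM_Thullen} applies, again by \eqref{EQ_large}.

\smallskip\noindent\textsc{Proof of (c).}
The condition is local and is not affected by constant factors. It is inherited outside the caps, and it holds on $T$ by \eqref{EQ_f}. On $A'\cap P$ it follows from \eqref{EQ_htilde}, because $\log r$ is $2$-Lipschitz and $\omega_\B\ge c\,|d\zeta|^2$ on $\{r>0\}\cap9\B$.

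\smallskip\noindent\textsc{Proof of (d).}
Suppose that $y$ lies on a free hyperplane of $\{\rho'>0\}$ and that $\rho'(y)>1/M$. If $y\in A'$ is outside the caps, then $y$ lies on a free hyperplane of $Y^+$ and $\rho(y)>1/(\Lambda M)$. So $y$ belongs to some $H_j\subset P_j$, which is a contradiction.

If $y\in A'\cap P_j$, then $r\ge c/(\Lambda M)$ at $y$. If $y\in T_j$, then $|1-v|\ge cs$, and hence $\rho_E(y)\ge cs\rho^*(y)\ge c/(\Lambda M)^2$. In both cases $\pi'(y)$ lies within distance $C\log(\Lambda M)<R_0$ of $\pi(H_j)$, and therefore on it. This forces $y\in T_j$ and $v(y)=0$. But such a point is critical for $\pi'$, which is again a contradiction.

\Step4 \textit{The embedding.}
The map
\[
\Theta(z,v):=\frac1{d\cdot(1-v)}\,\big(\sqrt s\,z,\ 2s\big)
\]
is holomorphic and injective for $v\ne1$. We regard its values as points of the cap chart. On $T$ its last component has modulus at most $3a+Cs$, by \eqref{EQ_sigma}. Since $1-|v|^{2d}=2d\Re(1-v)+O(|1-v|^2)$, we also have
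\[
r\circ\Theta=\frac{s\,\rho_E}{d^2|1-v|^2}+O(s).
\]
The first term has the sign of $\rho^*$, and its modulus is at most $C(s/|1-v|)^\varepsilon|\rho^*|\le C|\rho^*|$. Hence $r\circ\Theta\ge-C/\Lambda-C/M$ on $T$, and so $\Theta(T)\subset B_0$.

Next, put $\gamma:=\Theta\circ\sigma$. Then
\[
\gamma(Z,W)=\frac{1-w}{d\cdot(1-v)}\,(Z,W+s),
\]
so that $|\gamma-\id|\le C/M$ on $A_a\cap B_a$. Apply Proposition~\ref{PR_split} to all the caps at once, and define
\[
\iota:=\alpha\ \text{ on }A',\qquad\iota:=\beta\circ\Theta_j\ \text{ on }T_j.
\]
The relation $\alpha=\beta\circ\gamma$ shows that $\iota$ is well defined, and (B) is the bound for $\alpha$.

The map $\iota$ is injective on $A'$ and on $\bigcup_jT_j$. Suppose that $\alpha(y)=\beta(\Theta_j(p))$ with $y\in A'$ and $p\in T_j$. Then $y$ lies within distance $C/M$ of $\Theta_j(p)$, so $y\in A_0\cap B_0\cap P_j$. Hence $\beta(\gamma(y))=\beta(\Theta_j(p))$, which gives $\sigma_j(y)=p$. By the definition of $G$, this implies $|W_j(y)|<3a$. So $y$ and $p$ are the same point of $Y'$, and $\iota$ is injective.
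\end{proof}

\section{Proof of Theorem~\ref{TH_main}}\label{S_main}
Let $\HH$ be $R$-separated with $R\ge R_0$. We start the induction from the ball or from the Thullen domain, according to the position of the point at which $S_X$ is to be estimated.

\subsection{The initial triples}
We are free to apply an automorphism of $\B$ to $\HH$. Consider the following two triples, both with $Y_0:=\C^n$.
\begin{itemize}
\item[(I)] If the origin has distance $t$ from $\B\cap\bigcup\HH$, put
\[
\pi_0:=\id,\qquad\rho_0(p):=\mu(1-|p|^2),\qquad\mu:=M^{-1}\cosh^2t.
\]
\item[(II)] If $\{w=0\}\in\HH$, put
\[
\pi_0(z,v):=(z,v^d),\qquad\rho_0:=\mu\rho_E,\qquad\mu:=M^{-1}\cosh^2R.
\]
\end{itemize}
Conditions (a) and (c) are clear. Condition (d) follows from the identity $1-|p|^2=\cosh^{-2}k_\B(0,p)$. By Lemma~\ref{LM_zoom} and Remark~\ref{RM_Thullen}, there is $\mu_1=\mu_1(n,d,\varepsilon)\ge10$ such that (b) holds for $\mu\ge\mu_1$. Define $t_1>0$ by $\cosh^2t_1=M\mu_1$. Then (I) is admissible for $t\ge t_1$, and (II) is admissible once $R_0\ge t_1$.

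\subsection{Passage to the limit}
\begin{proposition}\label{PR_limit}
For either of these admissible triples, $\{\rho_0>1\}$ can be identified with an open subset of $X$ on which $\pi=\pi_0$. Moreover, there is an injective holomorphic map $F:X\to\C^n$ such that
\begin{equation}\label{EQ_sandwich}
\{\rho_0>4\}\subset F(X)\subset\{\rho_0\ge-2\}
\end{equation}
and, with $\omega$ the metric of Lemma~\ref{LM_metric} on $Y_0$,
\begin{equation}\label{EQ_move}
\dist_\omega(F(y),y)\le\frac C{M\rho_0(y)}\quad\text{whenever }\rho_0(y)\ge3.
\end{equation}
\end{proposition}

\begin{proof}
Proposition~\ref{PR_step} yields admissible triples $(Y_k,\pi_k,\rho_k)$ and embeddings $\iota_k:Y_{k+1}\to Y_k$ for all $k\ge0$. The sets $\Omega_k:=\{\rho_k>1\}$ form an increasing sequence, and on $\Omega_k$ we have $\pi_{k+1}=\pi_k$ and $\rho_{k+1}=\Lambda\rho_k$. Their union $X_\infty$ is a complex manifold with a holomorphic map to $\B$. It is connected and simply connected by Remark~\ref{RM_Morse}.

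We show that $X_\infty=X$. Let $y\in\Omega_i$ lie over a hyperbolic ball $V$ of radius $1$, and let $k\ge i$. The component of $\pi_k^{-1}(V)$ containing $y$ is a standard covering, so its $\pi_k^*\omega_\B$-diameter is bounded. By (c), we have $\rho_k\ge c\Lambda^{k-i}$ on it. For large $k$ it is therefore relatively compact in $\Omega_k$, and it coincides with the corresponding component in $X_\infty$. By (d), it meets no free hyperplane. Hence $X_\infty$ is a simply connected branched covering without free hyperplanes, and Remark~\ref{RM_universal} applies.

Consider the injective maps
\[
F_k:=\iota_0\circ\dots\circ\iota_{k-1}:\Omega_k\to\{\rho_0>-2\}.
\]
By Lemma~\ref{LM_metric}\,(A), the K\"ahler metrics of all the $Y_i$ are uniformly equivalent on $\{\rho_0\ge2\}$. Hence, by Proposition~\ref{PR_step}\,(B), the map $\iota_i$ moves a point $y$ with $\rho_0(y)\ge5/2$ by at most $C\Lambda^{-i}/(M\rho_0(y))$. Since $M$ is large and $\log\rho_0$ is Lipschitz, the successive images of a point with $\rho_0(y)\ge3$ stay in $\{\rho_0\ge\frac56\rho_0(y)\}$. Summing over $i$, we obtain \eqref{EQ_move} for every $F_k$.

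In particular, $F_k$ maps $\{\rho_0=3\}$ into $\{\rho_0<4\}$, and it maps the origin into the connected set $\{\rho_0>4\}$. It follows that
\[
F_k(\{\rho_0>3\})\supset\{\rho_0>4\}.
\]
By Montel's theorem, a subsequence of $(F_k)$ converges locally uniformly on $X$ to a holomorphic map $F$. This map satisfies \eqref{EQ_move}. It also satisfies \eqref{EQ_sandwich}, because $\{\rho_0\ge3\}$ is compact. So the Jacobian of $F$ is not identically zero. By Hurwitz's theorem it has no zeros, and $F$ is injective.
\end{proof}

Applied to (II), the proposition shows that $X$ is biholomorphic to a bounded domain. From now on, constants may also depend on $\varepsilon$, $M$ and $\Lambda$, and thus still only on $n$ and $d$. In both cases, \eqref{EQ_move} and Lemma~\ref{LM_metric}\,(A) give
\begin{equation}\label{EQ_centre}
|F(0)|\le C/\mu.
\end{equation}

Let $x\in X$. If $t(x)\ge t_1$, move $\pi(x)$ to the origin and use (I). After a deck transformation, $x$ is the point $0\in\Omega_0$. By \eqref{EQ_sandwich} and \eqref{EQ_centre},
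\begin{equation}\label{EQ_lower}
S_X(x)\ge1-C/\mu\ge1-Ce^{-2t(x)}.
\end{equation}
Hence $S_X(x)\ge1/2$ if $t(x)\ge t_2$, for a suitable constant $t_2$.

If $t(x)<t_2$, use (II), centred at a point of $\B\cap\bigcup\HH$ nearest to $\pi(x)$. For large $R_0$, we may identify $x$ with a point of the fixed compact set $\{\rho_E\ge\cosh^{-2}t_2\}$. By \eqref{EQ_sandwich} and \eqref{EQ_move}, the set $F(X)\subset2\B$ contains a ball of radius $c$ about $F(x)$. So $S_X(x)\ge c$ in this case too, and Theorem~\ref{TH_main} is proved.\qed

\section{Proofs of Theorems~\ref{TH_squeezing} and~\ref{TH_compact}}\label{S_last}

\subsection{The squeezing function}
\textsc{Proof of (B).} Let $s$ be the largest number such that $s\B\subset L(E)\subset\B$ for some invertible linear map $L$. Equivalently, some Hermitian form takes values in $[s^2,1]$ on $\partial E$. Averaging over $U(n-1)\times U(1)$, we may assume that this form is $b_1|z|^2+b_2|v|^2$. On $\partial E$ it equals $b_1(1-u^d)+b_2u$, where $u=|v|^2\in[0,1]$. Its minimum is $\min\{b_1,b_2\}$, so the best choice is $b_1=b_2=s^2$. Therefore
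\[
s^{-2}=\max_{0\le u\le1}(1-u^d+u)=s_d^{-2}.
\]

Let $x\in D$, and use (II) centred at $x$. By \eqref{EQ_sandwich} and \eqref{EQ_centre}, the domain $\Omega:=F(X)-F(x)$ satisfies
\[
(1-\eta)E\subset\Omega\subset(1+\eta)E,\qquad\eta:=Ce^{-2R}.
\]
This gives $S_X(x)\ge s_d(1-\eta)/(1+\eta)$.

Conversely, let $g\in\mathcal U(\Omega)$ with $g(0)=0$ and $s'\B\subset g(\Omega)$. The domain $E$ is convex and balanced. So the Schwarz Lemma, applied to $g$ and to $g^{-1}$, shows that
\[
\frac{s'}{1+\eta}\,\B\subset g'(0)E\subset\frac1{1-\eta}\,\B.
\]
Hence $s'\le s_d(1+\eta)/(1-\eta)$, which proves (B). Increasing $R_0$ if necessary, we may assume that
\begin{equation}\label{EQ_notball}
S_X\le(1+s_d)/2<1\quad\text{on }D.
\end{equation}

\medskip\noindent
\textsc{Proof of (A).} The lower bound follows from \eqref{EQ_lower}. For the upper bound we transport the estimate \eqref{EQ_notball} by automorphisms of the ball, as in \cite{DFW2}. Let $k_X$ be the Kobayashi distance of $X$. If $g\in\mathcal U(X)$ and $g(X)$ contains the hyperbolic ball of radius $b$ about $g(x)$, then it contains the one of radius $b-k_X(x,x')$ about $g(x')$. Thus
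\begin{equation}\label{EQ_Lip}
\artanh S_X(x)\le\artanh S_X(x')+k_X(x,x').
\end{equation}
Lift a shortest geodesic from $\pi(x)$ to $\B\cap\bigcup\HH$ to a path from $x$ to a point $x'\in D$. Consider the point of the geodesic at distance $u$ from $\pi(x')$. The hyperbolic ball of radius $u$ about it meets no hyperplane, so it lifts to $X$. The Kobayashi speed of the path at that point is therefore at most $\coth u$. The part of the path with $u\le1$ lies in a standard covering of the ball of radius $2$ about $\pi(x')$, so its Kobayashi diameter is bounded. Hence $k_X(x,x')\le t(x)+C$, and (A) follows from \eqref{EQ_notball} and \eqref{EQ_Lip}.\qed

\subsection{Compact quotients}
We need the following known result.

\begin{proposition}[Stover and Toledo {\cite[Section~5]{ST}}, Zheng \cite{Zheng}]\label{PR_ST}
Let $\Gamma\subset PU(n,1)$ be a torsion-free cocompact congruence arithmetic lattice of simple type, let $N\subset\B/\Gamma$ be a smooth totally geodesic divisor, and let $d\ge3$. Then some finite unramified covering of $\B/\Gamma$ admits a cyclic $d$-fold covering $Q$ branched along the preimage of $N$. The manifold $Q$ is projective and carries a K\"ahler metric of negative sectional curvature.
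\end{proposition}

Wide collars are provided by a familiar congruence argument. Let $\mathcal O$ be the ring of integers of $\mathbb Q(\sqrt2,i)$, and realize $\B$ as the set of negative lines of the form
\[
\langle p,p'\rangle:=p_1\overline{p_1'}+\dots+p_n\overline{p_n'}-\sqrt2\,p_0\overline{p_0'}.
\]
Denote by $*$ the field automorphism which fixes $i$ and sends $\sqrt2$ to $-\sqrt2$. It makes the form positive definite. Consider the matrices over $\mathcal O$ which preserve the form and are congruent to the identity modulo a large prime $m$. They define a lattice $\Gamma$ as in Proposition~\ref{PR_ST}. Let $e$ be the $n$-th basis vector, and let $\HH$ be the $\Gamma$-orbit of the hyperplane $e^\perp$.

For such a matrix $g$ put $b:=\langle ge,e\rangle-1\in m\mathcal O$. The Cauchy\,--\,Schwarz inequality for the definite form shows that $|b^*|\le2$, and that $b=0$ only if $ge=e$. If $b\neq0$, then its field norm $|b|^2|b^*|^2$ is at least $m^4$. Thus
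\[
|\langle ge,e\rangle|\ge m^2/2-1.
\]
The left-hand side is the hyperbolic cosine of the distance between $e^\perp$ and $(ge)^\perp$. So, for any given $R\ge R_0$, the family $\HH$ is $R$-separated if $m$ is large. Its image $N$ in $\B/\Gamma$ is then a smooth totally geodesic divisor.

Take $d=3$, and let $Q$ be given by Proposition~\ref{PR_ST}. The universal covering of $Q$ is a simply connected branched covering of $\B$ without free hyperplanes, so it is $X(\HH,3)$. By \eqref{EQ_notball}, it is not biholomorphic to $\B$. It contains a point $x$ with $t(x)=R/2$, and \eqref{EQ_lower} gives $S_X(x)>1-\delta$ if $R$ is large. This proves Theorem~\ref{TH_compact}.\qed

\begin{thebibliography}{99}
\bibitem{AFSW} L. Arosio, J.\,E. Forn{\ae}ss, N. Shcherbina and E.\,F. Wold, \textit{Squeezing functions and Cantor sets}, arXiv:1710.10305.
\bibitem{BS} D. Burns and S. Shnider, \textit{Spherical hypersurfaces in complex manifolds}, Invent. Math. \textbf{33} (1976).
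\bibitem{Dem} J.-P. Demailly, \textit{Complex analytic and differential geometry}, online book, 2012.
\bibitem{DGZ} F. Deng, Q. Guan and L. Zhang, \textit{Some properties of squeezing functions on bounded domains}, Pacific J. Math. \textbf{257} (2012).
\bibitem{Der} M. Deraux, \textit{A negatively curved K\"ahler threefold not covered by the ball}, Invent. Math. \textbf{160} (2005).
\bibitem{DFW} K. Diederich, J.\,E. Forn{\ae}ss and E.\,F. Wold, \textit{Exposing points on the boundary of a strictly pseudoconvex or a locally convexifiable domain of finite 1-type}, J. Geom. Anal. \textbf{24} (2014).
\bibitem{DFW2} K. Diederich, J.\,E. Forn{\ae}ss and E.\,F. Wold, \textit{A characterization of the ball in $\C^n$}, Internat. J. Math. \textbf{27} (2016).
\bibitem{For} F. Forstneri\v c, \textit{Noncritical holomorphic functions on Stein manifolds}, Acta Math. \textbf{191} (2003).
\bibitem{Frankel} S. Frankel, \textit{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989).
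\bibitem{GH} H. Guenancia and U. Hamenst\"adt, \textit{K\"ahler\,--\,Einstein metrics of negative curvature}, preprint, 2025.
\bibitem{GR} P. Gumenyuk and O. Roth, \textit{On the squeezing function for finitely connected planar domains}, arXiv:2011.13734.
\bibitem{LSY} K. Liu, X. Sun and S.-T. Yau, \textit{Canonical metrics on the moduli space of Riemann surfaces I}, J. Differential Geom. \textbf{68} (2004).
\bibitem{MS} G.\,D. Mostow and Y.-T. Siu, \textit{A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. \textbf{112} (1980).
\bibitem{NTT} T.\,W. Ng, C.\,C. Tang and J. Tsai, \textit{The squeezing function on doubly-connected domains via the Loewner differential equation}, arXiv:2007.10010.
\bibitem{Rosay} J.-P. Rosay, \textit{Sur une caract\'erisation de la boule parmi les domaines de $\C^n$ par son groupe d'automorphismes}, Ann. Inst. Fourier \textbf{29} (1979).
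\bibitem{Sol} A.\,Yu. Solynin, \textit{A note on the squeezing function}, arXiv:2101.03361.
\bibitem{ST} M. Stover and D. Toledo, \textit{Residual finiteness for central extensions of arithmetic lattices in $PU(n,1)$}, Michigan Math. J. \textbf{72} (2022).
\bibitem{Wong} B. Wong, \textit{Characterization of the unit ball in $\C^n$ by its automorphism group}, Invent. Math. \textbf{41} (1977).
\bibitem{Yau} S.-T. Yau, \textit{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982.
\bibitem{Yeung} S.-K. Yeung, \textit{Geometry of domains with the uniform squeezing property}, Adv. Math. \textbf{221} (2009).
\bibitem{Zheng} F. Zheng, \textit{Examples of non-positively curved K\"ahler manifolds}, Comm. Anal. Geom. \textbf{4} (1996).
\end{thebibliography}

\end{document}
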